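\documentclass[10pt,final,leqno]{siamltex}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{algorithm}
\usepackage{algpseudocode}

\newcommand{\complex}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\norm}[1]{\| #1 \|}
\newcommand{\xh}{\widehat{x}}
\newcommand{\eh}{\widehat{e}}
\newcommand{\bb}{\mathbf{b}}

\title{A Deterministic Eigensolver for Sparse Non-Hermitian Problems \\ in Nearly Quadratic Bit Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The eigensolvers that provably work for every non-Hermitian matrix cost at least one dense matrix multiplication, even when the matrix is sparse and only one eigenpair is wanted. We show that an eigenpair with backward error $\delta$ of any $n\times n$ matrix or matrix pencil with $m\ge n$ nonzero entries can be computed deterministically in $mn\,{\rm polylog}(n/\delta)$ bit operations. Nothing is assumed about eigenvalue gaps, diagonalizability, or regularity of the pencil. The algorithm approximates the resolvent, applied to one fixed vector, by polynomials on small squares. A contour integral shows that if a square has no good approximation, then either a smaller square has none, or the approximations on two adjacent squares differ by an approximate eigenvector. We also obtain partial Schur forms and, with a random starting vector, an eigenvalue that is nearly closest to a prescribed target.
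\end{abstract}

\begin{keywords}
sparse eigenvalue problem, non-Hermitian matrix, contour integral, bit complexity
\end{keywords}

\begin{AMS}
15A18, 65F15, 65F50, 68Q25
\end{AMS}

\pagestyle{myheadings}
\thispagestyle{plain}
\markboth{A DETERMINISTIC SPARSE EIGENSOLVER}{A DETERMINISTIC SPARSE EIGENSOLVER}

\section{Introduction}

Stability analysis and model reduction often require a few eigenpairs of a large, sparse, non-Hermitian matrix. The usual tool is the Arnoldi method. In exact arithmetic it reaches an invariant subspace after at most $n$ matrix-vector products, which cost $O(mn)$ operations for a matrix with $m$ nonzero entries. Orthogonalization, however, raises the total to $O(n^3)$. Stopping or restarting early gives no guarantee: intermediate Ritz values can behave arbitrarily~\cite{tebbens-meurant}, and restarting can discard the wanted eigenvector~\cite{embree}. This leaves a basic question. Can an eigenpair of an arbitrary sparse matrix be computed, with small backward error and in finite precision, for about the cost of $n$ matrix-vector products?

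The methods with guarantees for every input treat the matrix as dense. Armentano et al.~\cite{armentano} gave a stable polynomial-time homotopy method. Banks, Garza-Vargas, Kulkarni and Srivastava~\cite{bgks} compute a diagonalization with backward error $\delta$ in $n^{\omega+o(1)}{\rm polylog}(1/\delta)$ bit operations, where $\omega$ is the exponent of matrix multiplication. Demmel, Dumitriu and Schneider~\cite{dds} extended their approach to pencils in exact arithmetic. The last two methods add a random perturbation that separates the eigenvalues and makes the eigenvectors well conditioned. Removing this randomness is among the open problems collected in~\cite{simons}.

For linear systems, in contrast, sparsity is known to help. Peng and Vempala~\cite{peng-vempala} solved sparse systems in fewer than $n^\omega$ bit operations, and Nie~\cite{nie} improved their exponent. To pass from linear systems to eigenvalues one can use shifted inverse iteration, as analyzed in~\cite{bgvs}. That analysis depends on the eigenvalue gap and the eigenvector condition number, and sparse random perturbations that control these quantities were found in~\cite{ssz}. This route is again randomized. We know of no earlier bound of order $mn\,{\rm polylog}(n/\delta)$ for general sparse matrices, and of no deterministic bound below that of matrix multiplication.

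This paper answers the question affirmatively, with a deterministic algorithm that also handles arbitrary pencils. The cost is nearly quadratic when $m$ is nearly linear in $n$. The result concerns one eigenpair, or a few. It does not give the whole spectrum in nearly quadratic time.

Several ingredients are classical. Contour integrals of the resolvent applied to a vector are the basis of the eigensolvers of Sakurai and Sugiura~\cite{sakurai-sugiura} and Polizzi~\cite{polizzi}. Repeated subdivision of squares goes back to Weyl's root finder~\cite{weyl}. That two local solutions of the resolvent equation can differ only by eigenvectors is the starting point of local spectral theory (see~\cite{finch}). Our linear solver is Dixon's $p$-adic method~\cite{dixon} in a case where its modular inverse is the identity, and we claim no novelty for it. What we add is a subdivision rule that always makes progress, however nonnormal the problem is, together with a formulation in which all its linear systems fall in that case.

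\section{Overview}
\label{sec:overview}

All norms are 2-norms. The tolerance $\delta\le 1/8$ is a power of two, and $\ell=\lceil\log_2(n/\delta)\rceil$. The notation $\tO(\cdot)$ hides factors polynomial in $\ell$.

We call an $n\times n$ matrix $A$ \emph{admissible with cost $m\ge n$} if the following hold.
\begin{itemize}
\item $\norm{A}\le1$, and the entries of $A$ lie in $2^{-\beta}\ZZ[i]$ for some $\beta=O(\ell)$.
\item The products of $2^\beta A$ and $2^\beta A^*$ with a vector of $t$-bit Gaussian integers can be computed exactly with $O(m)$ operations on integers of $O(t+\ell)$ bits.
\end{itemize}
Any matrix of norm at most one with at most $m$ nonzero entries becomes admissible after halving it and rounding its entries to $O(\ell)$ bits. All outputs below are Gaussian rationals with $\tO(1)$ bits per entry.

\begin{theorem}
\label{thm:main}
Let $A$ and $B$ be admissible with cost $m$. A deterministic algorithm computes, in $\tO(mn)$ bit operations, a scalar $\lambda$ with $|\lambda|\le10$ and a vector $v\ne0$ such that
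$$
\norm{(A-\lambda B)v}\le\delta\norm{v}
\qquad\hbox{or}\qquad
\norm{(B-\lambda A)v}\le\delta\norm{v}.
$$
For $B=I$ the first alternative can always be achieved.
\end{theorem}

The second alternative represents the eigenvalue $1/\lambda$ of the pencil, which may be infinite. In the first, $(\lambda,v)$ is an exact eigenpair of $(A+E,B)$, where $E=-(A-\lambda B)vv^*/\norm{v}^2$ has norm at most $\delta$. The second has the same interpretation with $B$ perturbed.

\begin{theorem}
\label{thm:target}
Let $A$ be admissible with cost $m$, let $z_0\in2^{-\beta}\ZZ[i]$ satisfy $|z_0|\le2$, and let $\delta\le\epsilon\le1$ and $0<p\le1/2$. A randomized algorithm computes, in $\tO(\epsilon^{-2}mn\log(1/p))$ bit operations, a pair $(\lambda,v)$ with $v\neq0$ and $\norm{Av-\lambda v}\le\delta\norm{v}$. With probability at least $1-p$,
$$
|\lambda-z_0|\le(1+\epsilon)\,{\rm dist}(z_0,{\rm eig}(A))+\delta .
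$$
\end{theorem}

\begin{theorem}
\label{thm:schur}
Let $A$ be admissible with cost $m$, and let $1\le k<n$. A deterministic algorithm computes, in $\tO(kn(m+nk))$ bit operations, $k$ Householder vectors with the following property. If $U$ is the product of the corresponding reflectors, then the entries below the diagonal in the first $k$ columns of $U^*AU$ have Frobenius norm at most $\delta$.
\end{theorem}

Thus the first $k$ columns of $U$ are exact Schur vectors of a matrix within $\delta$ of $A$.

Write $S(c,r)$ for the closed axis-parallel square with center $c$ and side $2r$. Fix a vector $b$ with $\norm{b}\le1$. On each square we look for a polynomial $x(w)$ of moderate size with $(A-wB)x(w)\approx b$, and call it a \emph{local resolvent}. Its failure to solve this equation is measured by a number called the \emph{defect}. A square is \emph{active at level $k$} if its computed defect is at least a threshold $\theta_k$. Algorithm D follows a sequence of active squares of decreasing size.

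\begin{algorithm}[h!]
{\it Algorithm D} (Descent on Active Squares)
\begin{algorithmic}[1]
\State Input: a square $S(c,r)$ that is active at level $0$. Set $k\gets0$.
\While{$r>\delta/32$}
\State Tile $S(c,4r)$ by 64 squares of side $r$, and compute their local resolvents.
\If{some tile is active at level $k+1$}
\State Replace $S(c,r)$ by that tile and set $k\gets k+1$.
\Else
\State On each interior edge, evaluate the difference of the two adjacent local resolvents at $2q^2+1$ equally spaced points, endpoints included.
\State Return the difference $v$ of largest norm and the point $\lambda$ where it occurs.
\EndIf
\EndWhile
\State Return $\lambda=c$ and the vector $v$ of Lemma~\ref{lemma:terminal}.
\end{algorithmic}
\end{algorithm}

The analysis is organized as follows.
\begin{itemize}
\item Section~\ref{sec:local} defines local resolvents, fixes $q$ and the thresholds, and shows that one local resolvent costs $\tO(mn)$ bit operations.
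\item Section~\ref{sec:descent} proves that both exits of Algorithm D return an eigenpair with backward error at most $\delta$.
\item Section~\ref{sec:start} finds an initial active square and proves Theorems~\ref{thm:main} and~\ref{thm:target}.
\item Section~\ref{sec:deflation} proves Theorem~\ref{thm:schur} by deflation.
\end{itemize}

\section{Local Resolvents}
\label{sec:local}

\subsection{Parameters}
Increase $\beta$ if necessary so that $\beta\ge2\ell+6$. The vector $b$ and the center and half-side of the initial square will lie in $2^{-\beta}\ZZ[i]$. That square will satisfy $|c|\le8$ and $r\le1$, with $r$ a power of two.

One step of Algorithm D halves $r$ and moves each coordinate of $c$ by at most $7r/2$. Hence there are at most $\ell+5$ steps. Every square that occurs has $|c|\le18$ and $r\le1$, with $c$ and $r$ in $2^{-\beta}\ZZ[i]$. Set
\begin{equation}
\label{eqn:thresholds}
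\theta_k=2^{-\ell-4}(\delta/256)^k,\qquad \theta_*=\theta_{\ell+5}.
\end{equation}
Let $s$ be the least integer, and then $q$ the least power of two, such that
\begin{equation}
\label{eqn:parameters}
s\ge4\beta,\qquad \mu:=2^{-s}\le\frac{\delta\theta_*^2}{512},\qquad q\ge s+3 .
\end{equation}
Then $s$ and $q$ are $O(\ell^2)$, and $2^q\ge8/\mu$.

\subsection{Construction}
Given $S(c,r)$, put $\rho=2r$. We identify $x=(x_0,\ldots,x_{q-1})\in\complex^{nq}$ with the polynomial
$$
x(w)=\sum_{j=0}^{q-1}x_j\Bigl(\frac{w-c}{\rho}\Bigr)^j .
$$
In the same basis, the residual $e(w)=(A-wB)x(w)-b$ has coefficient vector $e=Lx-\bb$, where $\bb=(b,0,\ldots,0)$ and
$$
(Lx)_j=(A-cB)x_j-\rho Bx_{j-1},\qquad 0\le j\le q,\qquad x_{-1}=x_q=0 .
$$
Note that $\norm{L}\le21$. Define
$$
\Phi(x)=\bigl(\norm{Lx-\bb}^2+\mu^2\norm{x}^2\bigr)^{1/2},\qquad \varphi=\min_x\Phi(x).
$$
The number $\varphi$ is the \emph{defect} of the square. Taking $x=0$ shows that $\varphi\le1$.

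On $S(c,r)$ we have $|w-c|/\rho\le2^{-1/2}$. The Cauchy--Schwarz inequality therefore gives, for every $x$,
\begin{equation}
\label{eqn:pointwise}
\norm{e(w)}\le\sqrt2\,\Phi(x),\qquad \norm{x(w)}\le\sqrt2\,\Phi(x)/\mu,\qquad w\in S(c,r).
\end{equation}

The minimizer of $\Phi$ solves the normal equations
\begin{equation}
\label{eqn:normal}
(\mu^2I+L^*L)\,x=L^*\bb .
\end{equation}
The \emph{local resolvent} of the square is a dyadic rounding $\xh$ of this minimizer with $\norm{\xh-x}\le\mu^2$. The \emph{computed defect} is $\Phi(\xh)$. Since $\varphi\le\Phi(\xh)\le\varphi+22\mu^2$, for $k\le\ell+5$ we have
\begin{equation}
\label{eqn:active}
\varphi\ge\theta_k\ \Longrightarrow\ \hbox{the square is active at level $k$}\ \Longrightarrow\ \varphi\ge\theta_k/2 .
\end{equation}

\subsection{Computing a local resolvent}
The term $\mu^2I$ in~(\ref{eqn:normal}) lies far below the last bit of $L^*L$. After scaling to integers, the matrix is therefore congruent to the identity modulo a large power of two. This makes Dixon's method inexpensive.

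\begin{lemma}
\label{lemma:dixon}
Let $C\in\ZZ[i]^{N\times N}$ and $g\in\ZZ[i]^N$ have entries of $O(s)$ bits, where $N\le2^{O(s)}$. Suppose that a product of $C$ with a vector of $s$-bit integers costs $O(m')$ operations on $O(s)$-bit integers, where $m'\ge N$. Then $M=I+2^sC$ is nonsingular, and $M^{-1}g$ can be computed exactly in $Nm's\,{\rm polylog}(Ns)$ bit operations.
\end{lemma}
\begin{proof}
Separating real and imaginary parts doubles $N$ and preserves the form of $M$, so we may assume that the data are real. Put $P=2^s$. The determinant of $M$ is congruent to $1$ modulo $P$, and hence is odd.

Let $g_0=g$. Given $g_j$, let $d_j\in\{0,\ldots,P-1\}^N$ be its residue modulo $P$, and set
$$
g_{j+1}=\frac{g_j-Md_j}{P}=\frac{g_j-d_j}{P}-Cd_j .
$$
These are integer vectors. They satisfy
$$
\norm{g_{j+1}}_\infty\le\norm{g_j}_\infty/P+1+NP\max_{a,a'}|C_{aa'}|,
$$
so all their entries have $O(s)$ bits. Each step costs $O(m')$ operations on such integers. After $J$ steps, $u=\sum_{j<J}d_jP^j$ satisfies $Mu\equiv g\pmod{P^J}$.

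By Cramer's rule and Hadamard's inequality, each entry of $M^{-1}g$ is a fraction with odd denominator whose numerator and denominator are bounded by some $H=2^{O(Ns)}$. Choose $J=O(N)$ with $P^J>2H^2$. Such a fraction is determined by its residue modulo $P^J$, which is the corresponding entry of $u$. Rational number reconstruction recovers it in $Ns\,{\rm polylog}(Ns)$ bit operations~\cite{wang-pan}. Doing this for all $N$ entries stays within the stated bound.
\end{proof}

The entries of $L$ lie in $2^{-2\beta}\ZZ[i]$ and $s\ge4\beta$. Thus $C=2^sL^*L$ and $g=4^sL^*\bb$ have Gaussian integer entries, and multiplying~(\ref{eqn:normal}) by $4^s$ gives $(I+2^sC)x=g$. Lemma~\ref{lemma:dixon} applies with $N=nq$ and $m'=mq$. We round the exact solution to $O(s)$ bits per entry and evaluate $\Phi(\xh)^2$ exactly. A local resolvent and its computed defect therefore cost $\tO(mn)$ bit operations.

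\section{Convergence of the Descent}
\label{sec:descent}

The first lemma is the main step. A contour integral joins local resolvents on the tiles into an approximate resolvent on the original square. The only obstruction is their integral around the contour, and that integral equals a sum of jumps across interior edges.

\begin{lemma}
\label{lemma:gluing}
Suppose that $S(c,r)$ is active at level $k<\ell+5$ and that none of the 64 tiles of $S(c,4r)$ is active at level $k+1$. Then the pair returned in Step 8 of Algorithm D satisfies $v\ne0$ and $\norm{(A-\lambda B)v}\le\delta\norm{v}$.
\end{lemma}
\begin{proof}
Put $\theta=\theta_{k+1}$, and let $x^{(1)},\ldots,x^{(64)}$ be the local resolvents of the tiles. By~(\ref{eqn:pointwise}), for $w$ in tile $a$,
\begin{equation}
\label{eqn:tile}
\norm{(A-wB)x^{(a)}(w)-b}\le\sqrt2\,\theta,\qquad \norm{x^{(a)}(w)}\le\sqrt2\,\theta/\mu .
\end{equation}
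Subtracting the residuals on two adjacent tiles gives
\begin{equation}
\label{eqn:jump_residual}
\norm{(A-\lambda B)v}\le2\sqrt2\,\theta .
\end{equation}
It remains to bound $\norm{v}$ from below.

Let $\Gamma$ be the positively oriented boundary of $S(c,4r)$. For $\zeta\in\Gamma$ let $y(\zeta)=x^{(a)}(\zeta)$, where $a$ is the tile containing $\zeta$. This defines $y$ except at finitely many points. Put $f(\zeta)=(A-\zeta B)y(\zeta)-b$, and for $0\le j<q$ define
$$
X_j=\frac1{2\pi i}\oint_\Gamma\frac{\rho^j\,y(\zeta)}{(\zeta-c)^{j+1}}\,d\zeta,\qquad
E_j=\frac1{2\pi i}\oint_\Gamma\frac{\rho^j\,f(\zeta)}{(\zeta-c)^{j+1}}\,d\zeta,\qquad
F=\frac1{2\pi i}\oint_\Gamma y(\zeta)\,d\zeta .
$$
The contour has length $32r$, and $|\zeta-c|\ge4r=2\rho$ on it. Since $4\sqrt2/\pi<2$, the bounds~(\ref{eqn:tile}) give
$$
\norm{E_j}\le2^{1-j}\theta,\qquad \norm{X_j}\le2^{1-j}\theta/\mu .
$$

Integrate the identity $(A-cB)y(\zeta)=b+f(\zeta)+(\zeta-c)By(\zeta)$ against the same kernels. For $X=(X_0,\ldots,X_{q-1})$ we obtain
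$$
(LX-\bb)_j=\left\{
\begin{array}{ll}
E_0+BF, & j=0,\\
E_j, & 0<j<q,\\
-\rho BX_{q-1}, & j=q .
\end{array}\right.
$$
The last vector has norm at most $2^{3-q}\theta/\mu\le\theta$. The vectors $(E_j)_j$ and $\mu X$ each have norm at most $4\theta/\sqrt3$. Consequently
$$
\varphi\le\Phi(X)\le\norm{F}+6\theta .
$$
On the other hand, (\ref{eqn:thresholds}) and~(\ref{eqn:active}) give $\varphi\ge\theta_k/2=128\theta/\delta$. Hence
\begin{equation}
\label{eqn:F_large}
\norm{F}\ge122\,\theta/\delta .
\end{equation}

Each $x^{(a)}$ is a polynomial, so its integral around its own tile vanishes. Summing over the tiles expresses $2\pi iF$ as a signed sum of integrals of differences $d=x^{(a)}-x^{(a')}$ along the 112 interior edges. Each edge has length $r\le1$.

Markov's inequality, applied to the real parts of linear functionals of $d$, gives $\sup\norm{d'}\le(2q^2/r)\sup\norm{d}$ on an edge. Every point of the edge is within $r/(4q^2)$ of a sample point. Thus $\sup\norm{d}\le\norm{v}+\frac12\sup\norm{d}$, that is, $\sup\norm{d}\le2\norm{v}$. It follows that
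$$
\norm{F}\le\frac{112\cdot2}{2\pi}\norm{v}\le36\norm{v}.
$$
With~(\ref{eqn:F_large}) this gives $\norm{v}\ge3\theta/\delta$. Together with~(\ref{eqn:jump_residual}), this proves the lemma.
\end{proof}

If the descent reaches a very small active square, the residual of its local resolvent contains an approximate left eigenvector. One further solve converts it to a right eigenvector.

\begin{lemma}
\label{lemma:terminal}
Suppose that $S(c,r)$ is active at a level $k\le\ell+5$ and that $r\le\delta/32$. Then a vector $v\ne0$ with $\norm{(A-cB)v}\le\delta\norm{v}$ can be computed in $\tO(mn)$ bit operations.
\end{lemma}
\begin{proof}
Let $x$ be the exact minimizer of $\Phi$, and put $e=Lx-\bb$ and $\eh=L\xh-\bb$. The normal equations say that $L^*e=-\mu^2x$. Therefore
$$
\varphi^2=\norm{e}^2+\mu^2\norm{x}^2=-b^*e_0 ,
$$
and $\norm{e_0}\ge\varphi^2\ge\theta_*^2/4$ by~(\ref{eqn:active}). We also have $\norm{e}\le1$, $\mu\norm{x}\le1$ and $\norm{\eh-e}\le21\mu^2$. Using~(\ref{eqn:parameters}), we obtain
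$$
\norm{\eh_0}\ge\theta_*^2/5,\qquad \norm{\eh}\le2,\qquad \norm{L^*\eh}\le\mu+441\mu^2\le2\mu .
$$

Let $j<q$ be the first index with $\norm{\eh_{j+1}}\le2\norm{\eh_j}$. There is such an index, since otherwise $\norm{\eh_q}>2^q\theta_*^2/5\ge2$. Set $y=\eh_j$, so that $\norm{y}\ge\theta_*^2/5$. The $j$-th block of $L^*\eh$ is $(A-cB)^*\eh_j-\rho B^*\eh_{j+1}$. Since $\rho\le\delta/16$,
$$
\norm{(A-cB)^*y}\le2\rho\norm{y}+2\mu\le\Bigl(\frac\delta8+\frac{10\mu}{\theta_*^2}\Bigr)\norm{y}\le\frac\delta4\norm{y}.
$$

Put $M=A-cB+\mu^2I$. Then $4^sM=I+2^sC$, where $C=2^s(A-cB)$ has Gaussian integer entries. The entries of $y$ are dyadic with $O(s)$ bits. So Lemma~\ref{lemma:dixon} computes $z=M^{-1}y$ exactly in $\tO(mn)$ bit operations, whatever the condition number of $M$. From
$$
\norm{y}^2=y^*Mz\le\norm{M^*y}\,\norm{z}\le(\delta/4+\mu^2)\norm{y}\,\norm{z}
$$
we get $\norm{Mz}=\norm{y}\le(\delta/4+\mu^2)\norm{z}$. Hence $\norm{(A-cB)z}\le(\delta/2)\norm{z}$.

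Finally, scale $z$ by a power of two so that its largest entry has modulus near one, and round it to a vector $v$ with $\norm{v-z}\le(\delta/64)\norm{z}$. Since $\norm{A-cB}\le19$, we have $\norm{(A-cB)v}\le\frac{51}{64}\delta\norm{z}\le\delta\norm{v}$.
\end{proof}

\begin{theorem}
\label{thm:descent}
Started from a square $S(c_0,r_0)$ that is active at level $0$, Algorithm D uses $\tO(mn)$ bit operations and returns $\lambda$ and $v\ne0$ with
$$
\norm{(A-\lambda B)v}\le\delta\norm{v},\qquad |\lambda-c_0|\le10\,r_0 .
$$
\end{theorem}
\begin{proof}
The current square is always active at the current level. Lemmas~\ref{lemma:gluing} and~\ref{lemma:terminal} therefore give the residual bound.

At level $k$ the half-side is $r_k=2^{-k}r_0$, and each coordinate of the center differs from that of $c_0$ by at most $7(r_0-r_k)$. The returned point lies in the square of half-side $4r_k$ about that center. Thus $|\lambda-c_0|\le7\sqrt2\,r_0<10r_0$.

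The algorithm computes at most $64(\ell+5)$ local resolvents and applies Lemma~\ref{lemma:terminal} at most once. Step 7 evaluates $O(q^2)$ vector polynomials of degree less than $q$ at dyadic points. Done exactly, this takes $\tO(n)$ bit operations.
\end{proof}

\section{Choice of the Initial Square}
\label{sec:start}

\subsection{A deterministic start}
A nonzero holomorphic solution of the resolvent equation cannot exist on the whole Riemann sphere. The next proof is a quantitative form of this fact.

\medskip
{\it Proof of Theorem~\ref{thm:main}.}
Let $b$ be the first coordinate vector. Compute the local resolvent $x$ of $S(0,1)$ for the pencil $(A,B)$, and the local resolvent $\widetilde x$ of $S(0,1)$ for the pencil $(B,A)$. If the square is active at level $0$ for either pencil, apply Theorem~\ref{thm:descent} to that pencil.

Otherwise both computed defects are less than $\theta_0\le\delta/16$. On the unit circle define
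$$
d(w)=x(w)+w^{-1}\widetilde x(w^{-1}).
$$
Then
$$
(A-wB)d(w)=\bigl[(A-wB)x(w)-b\bigr]-\bigl[(B-w^{-1}A)\widetilde x(w^{-1})-b\bigr].
$$
The unit circle lies in $S(0,1)$, so~(\ref{eqn:pointwise}) gives $\norm{(A-wB)d(w)}\le2\sqrt2\,\theta_0<3\delta/8$.

The function $d$ is a trigonometric polynomial of degree at most $q$, and its constant coefficient is $x_0$. Since $\norm{Ax_0-b}<\theta_0$, we have $\sup\norm{d}\ge\norm{x_0}\ge3/4$. Evaluate $d$ at the rational points
$$
\pm\frac{1+it}{1-it},\qquad t=\frac{j}{2q},\quad -2q\le j\le2q .
$$
Every point of the circle is within arc length $1/(2q)$ of one of them. By Bernstein's inequality, one of them, say $\lambda$, satisfies $\norm{d(\lambda)}\ge\frac12\sup\norm{d}\ge3/8$. Return $\lambda$ and $v=d(\lambda)$. These evaluations cost $\tO(n)$ bit operations.

For $B=I$, run the algorithm with tolerance $\delta/2$. If it returns $\norm{v-\lambda Av}\le(\delta/2)\norm{v}$, then $|\lambda|\ge1/2$ because $\norm{A}\le1$. Hence $\norm{Av-\lambda^{-1}v}\le\delta\norm{v}$, and we return $(\lambda^{-1},v)$.
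\hfill$\Box$

\subsection{A start near a target}
A square containing an eigenvalue is active unless $b$ is almost orthogonal to the corresponding left eigenvector. A random $b$ avoids this with constant probability.

\medskip
{\it Proof of Theorem~\ref{thm:target}.}
Take $B=I$. At the cost of a factor of two we may assume that $\epsilon$ is a power of two. Let $\lambda_*$ be an eigenvalue nearest to $z_0$, let $y$ be a unit left eigenvector for it, and put $\Delta=|\lambda_*-z_0|\le3$.

Choose $b=2^{-a}\sigma$, where $\sqrt n\le2^a<2\sqrt n$ and $\sigma$ is uniform in $\{\pm1\}^n$. Then $\mathbb{E}|y^*\sigma|^2=1$ and $\mathbb{E}|y^*\sigma|^4\le3$. By the Paley--Zygmund inequality, $|y^*\sigma|\ge1/2$ with probability at least $3/16$. In that event $|y^*b|\ge1/(4\sqrt n)$.

If $\lambda_*\in S(c,r)$, every polynomial $x$ has a residual satisfying $y^*e(\lambda_*)=-y^*b$. By~(\ref{eqn:pointwise}), in the event above,
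$$
\varphi\ge|y^*b|/\sqrt2\ge\theta_0 .
$$
Thus every square containing $\lambda_*$ is then active at level $0$.

For each $R\in\{\delta,2\delta,4\delta,\ldots,4\}$ put $r=\epsilon R/32$. Consider the $O(\epsilon^{-2})$ squares $S(c,r)$ with $c\in z_0+2r\ZZ[i]$ that meet the disk $|w-z_0|\le R$. They satisfy the requirements of Section~\ref{sec:local}. Run Algorithm D from each of them that is active at level $0$.

Let $R$ be the least listed value with $R\ge\Delta$, so that $R\le\max\{2\Delta,\delta\}$. One of the squares for this $R$ contains $\lambda_*$. In the event above, Theorem~\ref{thm:descent} shows that its output satisfies
$$
|\lambda-z_0|\le\Delta+\sqrt2\,r+10r\le\Delta+\tfrac38\,\epsilon R\le(1+\epsilon)\Delta+\delta .
$$

Repeat with $O(\log(1/p))$ independent vectors $b$. Among all the outputs, together with that of Theorem~\ref{thm:main}, return the pair whose $\lambda$ is nearest to $z_0$. Every candidate satisfies the residual bound.
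\hfill$\Box$

\section{Partial Schur Forms}
\label{sec:deflation}

Deflation destroys sparsity. It does preserve cheap matrix-vector products, and these are all that Theorem~\ref{thm:main} needs.

\medskip
{\it Proof of Theorem~\ref{thm:schur}.}
Let $\delta'$ be a power of two between $\delta/(18k)$ and $\delta/(9k)$. We construct dyadic vectors $w_1,\ldots,w_k$ with $O(\ell)$ bits per entry and $1\le\norm{w_j}\le3$, where the first $j-1$ entries of $w_j$ vanish. Put
$$
H_j=I-2w_jw_j^*/\norm{w_j}^2,\qquad U_j=H_1\cdots H_j,\qquad U_0=I.
$$
These matrices are exactly unitary.

Suppose that $w_1,\ldots,w_j$ are known, and let $A_j$ be the trailing principal submatrix of order $n-j$ of $U_j^*AU_j$. We have
$$
U_j=I-\sum_{a\le j}y_aw_a^*,\qquad y_a=2U_{a-1}w_a/\norm{w_a}^2 .
$$
Each $y_a$ can be computed to accuracy $\delta'/(100k)$ by applying $a-1$ reflectors to $w_a$ with $O(\ell)$-bit arithmetic. Rounding errors only add in this computation, because the reflectors are unitary.

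Substituting these approximations in $U_j^*AU_j$, taking the trailing submatrix, and halving gives a matrix $\widetilde A$ with $\norm{\widetilde A-A_j/2}\le\delta'$. We keep $\widetilde A$ in factored form. It is then admissible with cost $O(m+nk)$. Theorem~\ref{thm:main}, with tolerance $\delta'$, gives $(\lambda,v)$ with $|\lambda|\le2$ and
$$
\norm{(A_j-2\lambda I)v}\le4\delta'\norm{v}.
$$

Let $v'$ be a unit multiple of $v$ whose first entry is real and nonnegative, and let $u_1$ be the first coordinate vector of $\complex^{n-j}$. The reflector defined by $v'+u_1$ maps $u_1$ to $-v'$, and $\sqrt2\le\norm{v'+u_1}\le2$. Define $w_{j+1}$ by rounding $v'+u_1$ to $O(\ell)$ bits and prepending $j$ zeros. The precision can be chosen so that the trailing block of $H_{j+1}$ has a first column $u$ with $\norm{u+v'}\le\delta'$. Then
$$
\norm{(A_j-2\lambda I)u}\le4\delta'+5\delta'=9\delta'.
$$

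The part of column $j+1$ of $U_{j+1}^*AU_{j+1}$ below the diagonal therefore has norm at most $9\delta'$. Later reflectors act only on coordinates beyond $j+1$, so they preserve this norm. After $k$ steps the Frobenius norm in question is at most $9\sqrt k\,\delta'\le\delta$. Each step costs $\tO(n(m+nk))$ bit operations.
\hfill$\Box$

\section{Conclusions}

An eigenpair of an arbitrary sparse matrix or pencil can be found deterministically, with small backward error, using $\tO(n)$ matrix-vector products on numbers of $\tO(1)$ bits and $\tO(n^2)$ further bit operations. No regularizing random perturbation is needed. The nonnormal behavior that such a perturbation would remove appears here as a disagreement between local resolvents, and that disagreement is itself an approximate eigenvector.

The result is a complexity bound. We have not optimized the constants or the powers of $\ell$, and we report no experiments. The guarantee is a backward one: for a highly nonnormal matrix, the computed $\lambda$ need not be close to an eigenvalue of the unperturbed matrix.

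Three questions remain. The first is whether the choice of $b$ in Theorem~\ref{thm:target} can be made deterministic at the same cost. The second is whether the dependence on $\epsilon$ in that theorem can be made polylogarithmic. The third is whether the entire spectrum of a sparse matrix can be computed in nearly quadratic bit complexity. The deflation of Section~\ref{sec:deflation} is efficient only for small $k$ and does not decide this.

\end{document}
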